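\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{p_{\mathrm E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\Alg}{\mathcal{A}}
\newcommand{\Tem}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Algorithmic Thresholds for Subgraphs of Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every graph $H$ on at most $(1-\eps)n$ vertices, and every $b$ up to $\exp(c\sqrt{\log n})$, we identify a density above which a copy of $H$ can be found in $G(n,p)$ in time $n^{O(b)}$, and below which stable algorithms, including polynomials of degree $o(b)$, fail. Up to a factor $n^{\eps}$, it is the larger of the expectation threshold and $n^{-1/d_b(H)}$, where $d_b$ is a block version of degeneracy. We also embed spanning graphs of maximum degree $\Delta\ge4$ in polynomial time for $p\ge n^{-1/(\Delta-1)+\eps}$. For almost all $\Delta$-regular graphs, polynomials of degree $o(n)$ cannot improve this exponent, although copies appear at $p=n^{-2/\Delta+o(1)}$.
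\end{abstract}

\section{Introduction}

We begin with an informal account; the definitions and exact statements follow it. The theorem of Johansson, Kahn and Vu \cite{JKV}, and its extension to non-vertex-balanced factors by Gerke and McDowell \cite{GM}, show that large graphs appear in $G(n,p)$ about as soon as first moments allow. This is now known for every graph. The proofs, however, give no efficient way to find a copy. Our main result, Theorem~\ref{main}, locates the density at which an arbitrary almost-spanning graph can be found. Above it, a greedy algorithm that places a few vertices at a time succeeds. Below it, every algorithm that is stable under small changes to its input fails. The idea behind the lower bound is that a graph which defeats the greedy algorithm has a subgraph whose embeddings admit very few local modifications. A newly inserted random edge is then almost never usable without a large change. A successful algorithm, on the other hand, must take up new edges at the same rate as it loses old ones.

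Formally, an \emph{embedding} of $H$ in a graph $G$ on $[n]$ is an injection $V(H)\to[n]$ that takes edges to edges. The graph $H$ may depend on $n$ and has $v(H)\le n$ vertices and $e(H)$ edges. Its \emph{expectation threshold} $\pE(H)$ is the least $p$ for which every subgraph of $H$ has at least one copy in $G(n,p)$ in expectation. Kahn and Kalai \cite{KK} conjectured that the threshold for containing $H$ is $O(\pE(H)\log n)$. Following the general threshold theorems of \cite{FKNP,PP}, a proof of this has recently appeared \cite{OAI}.

For a graph $F$ and $S\subseteq V(F)$, let $i_F(S)$ be the number of edges of $F$ with at least one end in $S$. For an integer $b\ge1$, define the \emph{$b$-degeneracy} of $H$ by
\[
d_b(H)=\max_{\emptyset\ne F\subseteq H}\ \min_{\substack{S\subseteq V(F)\\ 1\le |S|\le b}}\frac{i_F(S)}{|S|}.
\]
Thus $d_1(H)$ is the usual degeneracy, $d_b(H)$ is non-increasing in $b$, and $d_b(H)\ge1/2$ if $H$ has an edge. The parameter detects expansion as well as density. If $H$ is $\Delta$-regular and $\partial S$ is the edge boundary of $S$, then $i_H(S)=(\Delta|S|+|\partial S|)/2$. If also $\Delta\ge2$ and the girth exceeds $b$, then $d_b(H)=\Delta-1+1/b$, although $H$ has only $\Delta/2$ edges per vertex.

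An \emph{algorithm} $\Alg$ is a function of $G$ and of an independent random seed. It \emph{succeeds} if its output is an embedding of $H$ in $G$. For $0\le\tau\le1$, a \emph{$\tau$-resampling} $G'$ of $G\sim G(n,p)$ is obtained by selecting each pair of vertices independently with probability $\tau$, and deciding afresh whether each selected pair is an edge.

\begin{definition}
Let $L\ge1$. An algorithm has \emph{sensitivity} $L$ (at density $p$) if, for every $u\in V(H)$ and every $\tau$,
\[
\Pr\big(\Alg\text{ succeeds on }G\text{ and }G'\text{, and its outputs differ at }u\big)\le L\tau .
\]
The two runs use the same seed.
\end{definition}

There is no restriction on running time here. Normalised polynomials of degree $k$ have sensitivity $O(k)$, and bounded-depth circuits of polynomial size have polylogarithmic sensitivity (Lemma~\ref{examples}). Degree $k$ is the customary proxy for time $n^{O(k)}$, up to logarithmic factors in the exponent. Lower bounds for such classes are the standard evidence of hardness for random search problems. The model case is Karp's problem \cite{Karp} of finding a large independent set, where the greedy algorithm is optimal among local and low-degree algorithms \cite{GS,RV,GJW,Wein,HS}. We prove a statement of this kind for every target graph.

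\begin{theorem}\label{main}
Fix $0<\eps<1$ and let $c=\eps^2/2000$. Let $H$ be any graph with at least one edge and at most $n$ vertices, let $1\le b\le n^c$, and put
\[
\theta_b(H)=\max\big\{\pE(H),\,n^{-1/d_b(H)}\big\}.
\]
\begin{enumerate}
\item[(i)] If $v(H)\le(1-\eps)n$ and $p\ge n^{\eps}\theta_b(H)$, then a deterministic algorithm with running time $n^{O(b)}$ embeds $H$ in $G(n,p)$ with high probability (w.h.p.).
\item[(ii)] Suppose that $\log(2b)\log(2\min\{b,\Delta(H)\})\le c\log n$. If $p\le n^{-\eps}\theta_b(H)$, then every algorithm of sensitivity $L$ succeeds with probability at most $2(L/b)^{1/3}+o(1)$.
\end{enumerate}
\end{theorem}

The condition in (ii) holds for every $H$ when $2b\le\exp(\sqrt{c\log n})$, and allows $b$ to be a power of $n$ when $H$ has bounded degree. For graphs with small separators there is no gap between existence and construction.

\begin{corollary}\label{minor}
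Fix $\eps>0$ and a proper minor-closed class, such as the planar graphs. If $H$ belongs to the class, $v(H)\le(1-\eps)n$ and $p\ge n^\eps\pE(H)$, then w.h.p.\ $H$ can be embedded in $G(n,p)$ in polynomial time.
\end{corollary}

We next consider spanning graphs of maximum degree $\Delta$. The matching argument of Alon and F\"uredi \cite{AF} finds these for $p\ge n^{-1/\Delta+o(1)}$; see also \cite{DKRR}. Embedding methods developed for universality reach the exponent $1/(\Delta-1)$ for almost-spanning graphs \cite{CFNS}, and $1/(\Delta-1/2)$ for spanning graphs \cite{FN}. As discussed in \cite{FN,CMMR}, these methods meet a barrier at $1/(\Delta-1)$. Campos, Morris, Morris and Riordan \cite{CMMR} recently passed it with an existence proof based on containers. The next two theorems show that this exponent is attainable in polynomial time for spanning graphs, and that the barrier applies to all stable algorithms.

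\begin{theorem}\label{spanning}
Fix $\Delta\ge3$ and $\eps>0$. Let $H$ have $n$ vertices and maximum degree at most $\Delta$. If $\Delta=3$, assume that at least $n/2$ vertices lie on no cycle of length $3$ or $4$. For $p\ge n^{-1/(\Delta-1)+\eps}$, a randomised polynomial-time algorithm embeds $H$ in $G(n,p)$ w.h.p.
\end{theorem}

\begin{theorem}\label{linear}
Fix $\Delta\ge3$, $0<\eps\le1/5$ and $0<\beta<1$. Let $H$ be a $\Delta$-regular graph on $n$ vertices in which every set $S$ of at most $\beta n$ vertices spans at most $(1+\eps)|S|$ edges. For $p\le n^{-1/(\Delta-1)-\eps}$, every algorithm of sensitivity $o(n)$ succeeds with probability $o(1)$.
\end{theorem}

The range $o(n)$ is best possible, since exhaustive search has sensitivity $\Delta n$.

Almost all $\Delta$-regular graphs satisfy the hypotheses of both theorems, for a suitable $\beta=\beta(\Delta,\eps)$ \cite{Bol,HLW}. Almost all are also $\Delta$-connected \cite{Bol}, so their maximum density
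\[
m(H)=\max\{e(J)/(v(J)-1): J\subseteq H,\ v(J)\ge2\}
\]
is $\Delta/2+o(1)$. A graph of bounded degree has threshold $O(n^{-1/m(H)}\log n)$ \cite{FKNP,KMP}. Hence a typical $\Delta$-regular graph appears at $n^{-2/\Delta+o(1)}$, while its algorithmic threshold, in the sense of these theorems, is $n^{-1/(\Delta-1)+o(1)}$. For cubic graphs the exponents are $2/3$ and $1/2$.

\section{Preliminaries}

Logarithms are natural and $n$ is sufficiently large throughout. We use three known results.

\begin{theorem}[Janson \cite{Jan}]\label{janson}
Let $(A_j)$ be a finite family of nonempty sets of pairs, with repetitions allowed, and let $I_j$ indicate that $A_j\subseteq E(G(n,p))$. For weights $w_j>0$ put $X=\sum_j w_jI_j$ and $\Lambda=\sum w_jw_{j'}\E I_jI_{j'}$, where the second sum is over ordered pairs with $A_j\cap A_{j'}\neq\emptyset$, including $j=j'$. Then $\Pr(X=0)\le\exp(-(\E X)^2/\Lambda)$.
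\end{theorem}

The usual statement has unit weights. Rational weights follow by repeating sets and rescaling, and real weights by continuity.

\begin{theorem}[Blakley, Roy \cite{BR}]\label{br}
If $A$ is a symmetric matrix and $v$ a unit vector, both with nonnegative entries, then $\langle v,A^Kv\rangle\ge\langle v,Av\rangle^K$ for every positive integer $K$.
\end{theorem}

\begin{theorem}[Gabber, Galil \cite{GG}]\label{gg}
For every $N$ one can construct in polynomial time an acyclic digraph with $O(N)$ vertices and arcs, having $N$ inputs of in-degree zero and $N$ outputs of out-degree zero, in which any $j$ inputs are joined to any $j$ outputs by $j$ vertex-disjoint directed paths.
\end{theorem}

We now record the standard examples of algorithms with small sensitivity.

\begin{lemma}\label{examples}
\begin{enumerate}
\item[(a)] Let $f_{u,x}$, for $u\in V(H)$ and $x\in[n]$, be polynomials of degree at most $k$ in the edge indicators, possibly depending on the seed, with $\E\sum_xf_{u,x}^2\le\gamma$ for each $u$. Output $\phi$ if, for each $u$, we have $f_{u,\phi(u)}\ge2/3$ and $f_{u,x}\le1/3$ for all other $x$. For $k,\gamma\ge1$ this algorithm has sensitivity $9\gamma k$.
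\item[(b)] Let $p\ge n^{-2}$ be a power of $1/2$. If the binary digits of each $\phi(u)$ are computed by Boolean circuits of constant depth $k$, unbounded fan-in and size $s\ge n$, then the sensitivity is $O((\log s)^{k+1})$.
\item[(c)] Returning the first embedding in a fixed order has sensitivity $2e(H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In the $p$-biased Fourier basis, a polynomial $f$ of degree at most $k$ satisfies
\[
\E(f(G)-f(G'))^2=2\sum_A\big(1-(1-\tau)^{|A|}\big)\hat f(A)^2\le2\tau k\,\E f^2 .
\]
If the outputs differ at $u$, then $\sum_x(f_{u,x}(G)-f_{u,x}(G'))^2\ge2/9$. Apply Markov's inequality.

(b) Write each edge indicator as a conjunction of uniform bits. By Boppana's theorem \cite{Bop}, each digit has total influence $O((\log s)^k)$ in these bits. Resample the bits of the selected pairs one at a time, and take a union bound over these steps and the $O(\log n)$ digits.

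(c) The set of selected pairs is independent of $G$, and it is also independent of $G'$. So each output uses a selected pair with probability at most $\tau e(H)$. If neither does, then both are embeddings in both graphs, and they coincide.
\end{proof}

\begin{lemma}\label{pEbound}
If $H$ has an edge and maximum degree at most $\Delta$, then $\pE(H)\le(\ee\Delta)^2n^{-1/m(H)}$.
\end{lemma}

\begin{proof}
It suffices to consider $J\subseteq H$ without isolated vertices. Say $J$ has $v$ vertices and $\kappa$ components. It has at most $n^\kappa\Delta^v$ automorphisms, and there are at least $(n/\ee)^v$ injections $V(J)\to[n]$. Since $v-\kappa\ge e(J)/m(H)$ and $v\le2e(J)$, its expected number of copies is at least $\big((\ee\Delta)^{-2}n^{1/m(H)}p\big)^{e(J)}$.
\end{proof}

A \emph{$(b,d)$-ordering} of $H$ is a partition $V(H)=S_0\cup S_1\cup\dots\cup S_m$ with the following property. For each $i\ge1$ the \emph{block} $S_i$ has between $1$ and $b$ vertices, and for every $T\subseteq S_i$, at most $d|T|$ edges have one end in $T$ and the other in $T\cup S_0\cup\dots\cup S_{i-1}$. There is no condition on $S_0$.

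\begin{lemma}\label{ordering}
A $(b,d_b(H))$-ordering with $S_0=\emptyset$ can be found in time $n^{O(b)}$.
\end{lemma}

\begin{proof}
Choose $S$ with $1\le|S|\le b$ minimising $x=i_H(S)/|S|$, so that $x\le d_b(H)$. For $T\subseteq S$, the number of edges that meet $T$ but not $S\setminus T$ is $i_H(S)-i_H(S\setminus T)\le x|T|$. Make $S$ the last block and repeat in $H-S$.
\end{proof}

\section{Theorem \ref{main}}

\subsection{The algorithm}

Part (i) follows from Lemma~\ref{ordering} and the next proposition. We allow some vertices to be placed in advance, as this is needed for Theorem~\ref{spanning}.

\begin{proposition}\label{embed}
Fix $0<\eps,\gamma<1$. Let $H$ be given with a $(b,d)$-ordering, where $b\le n^{\eps/30}$, and let $p\ge n^\eps\max\{\pE(H),n^{-1/d}\}$. Fix an injection $\phi_0:S_0\to[n]$ and a set $Z\subseteq[n]\setminus\phi_0(S_0)$ with $|Z|\ge v(H)-|S_0|+\gamma n$. W.h.p., in time $n^{O(b)}$ we can extend $\phi_0$ to an injection that maps $V(H)\setminus S_0$ into $Z$, and maps every edge not inside $S_0$ to an edge of $G(n,p)$.
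\end{proposition}

Note that $d\le1/\eps$, since $p\le1$. Let $E_i$ be the set of edges with one end in $S_i$ and the other in $S_0\cup\dots\cup S_i$, so $|E_i|\le db$. The ends of these edges outside $S_i$ are the \emph{roots} of block $i$. Suppose the roots have been placed outside a set $W\subseteq[n]$. An \emph{extension in $W$} is an injection $S_i\to W$ which, together with this placement, maps $E_i$ into $E(G(n,p))$.

Many blocks may share a root, or contain copies of the same rare subgraph. The next lemma uses the expectation threshold to control both kinds of competition.

\begin{lemma}\label{many}
Let $H$, its ordering and $p$ be as in Proposition~\ref{embed}. Fix $W\subseteq[n]$ with $|W|\ge n^{1-\eps/20}$, a nonempty set $I$ of blocks, and an injection into $[n]\setminus W$ of the set of all their roots. The probability that no block in $I$ has an extension in $W$ is at most $\exp(-|I|n^{\eps/4})$.
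\end{lemma}

\begin{proof}
We may assume that $E_i\neq\emptyset$ for all $i\in I$. A \emph{pattern} of block $i$ is a nonempty set $J\subseteq E_i$. Its vertices in $S_i$ are \emph{free}. Let $f(J)$ be their number, and put $\mu(J)=n^{f(J)}p^{|J|}$. Two patterns are \emph{alike} if some isomorphism between them fixes every root and maps free vertices onto free vertices. Let $N(J)$ be the number of blocks with a pattern alike to $J$. We claim that, with $C=3/\eps$,
\begin{equation}\label{patterns}
N(J)\le C\mu(J)\,n^{-\eps|J|/2}.
\end{equation}
The ordering gives $|J|\le df(J)$, so $\mu(J)\ge n^{\eps|J|}$. This proves the claim if $N=N(J)\le2/\eps$. Otherwise, take the union of $N$ alike patterns from distinct blocks. Their common roots lie in none of these blocks. The union is a subgraph of $H$ with $N|J|$ edges, at most $|J|+Nf(J)$ vertices and at least $N!$ automorphisms. By the definition of $\pE(H)$,
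\[
(N/\ee)^N\le N!\le n^{|J|}\big(\mu(J)n^{-\eps|J|}\big)^N .
\]
Taking $N$th roots gives (\ref{patterns}).

Let $X_i$ be the number of extensions of block $i$ divided by its mean, and let $X=\sum_{i\in I}X_i$. In the notation of Theorem~\ref{janson}, $\E X=|I|$ and
\[
\Lambda=\sum_{i,i'\in I}\E\big[p^{-O}\,\mathbf 1_{\{O>0\}}\big].
\]
Here $O$ is the number of pairs common to the images of $E_i$ and $E_{i'}$ under independent uniform injections $\omega:S_i\to W$ and $\omega':S_{i'}\to W$.

Fix $i$ and $\omega$. If the common pairs are the image of the pattern $J\subseteq E_i$, then block $i'$ has a pattern alike to $J$, and the image of $\omega'$ contains $f(J)$ specified vertices. The latter event has probability at most $(b/|W|)^{f(J)}$. We have $f(J)\le2|J|$, and block $i$ has at most $(db)^t$ patterns of size $t$. So by (\ref{patterns}) the sum over $i'$ is at most
\[
\sum_J\frac{N(J)}{\mu(J)}\Big(\frac{bn}{|W|}\Big)^{f(J)}
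\le C\sum_{t\ge1}\big(db^3n^{-2\eps/5}\big)^t\le n^{-\eps/4}.
\]
Thus $\Lambda\le|I|n^{-\eps/4}$, and Theorem~\ref{janson} completes the proof.
\end{proof}

The algorithm uses a sequence of reservoirs. This device was used for single vertices in the embedding of degenerate graphs in \cite{Nen}; see also \cite{FN}.

\begin{proof}[Proof of Proposition~\ref{embed}]
Let $k=\lfloor10/\eps\rfloor+1$. Partition $Z$ into $Z_1,\dots,Z_k$ with $|Z_j|=\lfloor\gamma n/k\rfloor$ for $j\ge2$. Treat the blocks in order. For each, find by exhaustive search the least $j$ such that it has an extension in the unused part of $Z_j$, and use one such extension. Stop if there is no such $j$.

Put $m_j=n^{1-(j-1)\eps/10}$. Consider all choices of
\begin{itemize}
\item an index $j\le k$ and a set $U\subseteq Z_j$ with $|U|\le bm_j$ and $|Z_j\setminus U|\ge\gamma n/(2k)$;
\item a set $I$ of $\lceil m_{j+1}\rceil$ blocks, with an injective placement of their roots outside $Z_j\setminus U$.
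\end{itemize}
For each $j$ there are $\exp(O(|I|\,b\,n^{\eps/10}\log n))$ choices. By Lemma~\ref{many} and a union bound, w.h.p.\ for every choice some block in $I$ has an extension in $Z_j\setminus U$. Assume this holds.

We show by induction that at most $m_j$ blocks fail in all of $Z_1,\dots,Z_{j-1}$. This is trivial for $j=1$. Suppose it holds for some $j\le k$, and let $U$ be the set of vertices of $Z_j$ in use when the algorithm ends. Then $|U|\le bm_j$. Also $|Z_j\setminus U|\ge\gamma n/(2k)$: for $j=1$ this follows from the size of $Z$, and for $j\ge2$ from $bm_j=o(n)$. A block that failed in $Z_j$ has its roots outside $Z_j\setminus U$ and has no extension there. So fewer than $\lceil m_{j+1}\rceil$ blocks failed in $Z_j$, which completes the induction. Since $m_{k+1}<1$, every block is placed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{minor}]
We may assume that $H$ has an edge and $\eps<1$. Let $\rho=\max_{F\subseteq H}e(F)/v(F)\ge1/2$, so that $\pE(H)\ge n^{-1/\rho}$. By the separator theorem \cite{AST}, there is a constant $b$ such that every $F$ in the class has a set of at most $\eps v(F)/4$ vertices whose removal leaves components of order at most $b$. No edge meets two of these components. So if $F\subseteq H$, one component $S$ has $i_F(S)/|S|\le\rho/(1-\eps/4)$. Hence $\theta_b(H)\le n^{\eps/2}\pE(H)$, and Theorem~\ref{main}(i) applies with $\eps/2$.
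\end{proof}

\subsection{Nearby embeddings}

We turn to part (ii). If $p\le n^{-\eps}\pE(H)$, then some subgraph of $H$ has at most $n^{-\eps}$ copies in expectation, and we are done. So put $d=d_b(H)$ and assume that $p\le n^{-1/d-\eps}$. Choose a nonempty $F\subseteq H$ such that
\begin{equation}\label{core}
i_F(S)\ge d|S|\qquad\text{for all }S\subseteq V(F)\text{ with }|S|\le b .
\end{equation}
In particular $F$ has no isolated vertices. Call two embeddings $\phi,\psi$ of $F$ \emph{close} if
\[
\sum_{u:\ \phi(u)\ne\psi(u)}\deg_F(u)\le b.
\]
We show that the embeddings close to a given one use few edges in total, even in a random graph much denser than $G(n,p)$. Put $q=n^{-1/d-\eps/2}$ and $\lambda=\eps/32$. Call a graph \emph{sparse} if every set of $t\le n^{\eps/16}$ vertices spans at most $(1-2\lambda)dt$ edges.

\begin{lemma}\label{sparse}
W.h.p.\ $G(n,q)$ is sparse.
\end{lemma}

\begin{proof}
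Let $a=(1-2\lambda)d\ge1/4$. Since $d\ge1/2$ we have $1/a\le1/d+\eps/4$, so $q\le n^{-1/a-\eps/4}$. The failure probability is at most $\sum_{t\le n^{\eps/16}}n^t(t^2q)^{at}\le\sum_{t\ge1}n^{-\eps at/8}=o(1)$.
\end{proof}

The closure operation in the next proof goes back to Shelah and Spencer \cite{SS}.

\begin{lemma}\label{rigid}
Let $\phi$ be an embedding of $F$ in a sparse graph $\Gamma$. The embeddings of $F$ in $\Gamma$ that are close to $\phi$ together use at most $n^{\eps/8}e(F)$ edges.
\end{lemma}

\begin{proof}
Call a vertex of $F$ \emph{light} if its degree is at most $b$. Fix $u\in V(F)$. Let $N_0=\{u\}$, and obtain $N_{j+1}$ from $N_j$ by adding all neighbours of its light vertices. Put $r=\lceil\lambda^{-1}\log(2b)\rceil$. By the hypothesis of Theorem~\ref{main}(ii),
\[
|N_r|\le(2\min\{b,\Delta(H)\})^r\le n^{2c/\lambda},\qquad\text{and so}\qquad |N_r|/\lambda+b\le n^{\eps/16}.
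\]

Start with $B=\phi(N_r)$. For as long as possible, add to $B$ a set $T$ disjoint from it such that
\[
1\le|T|\le b\qquad\text{and}\qquad e_\Gamma(B\cup T)-e_\Gamma(B)\ge(1-\lambda)d|T| .
\]
Whenever $|B|\le n^{\eps/16}$, sparseness gives $(1-\lambda)d(|B|-|N_r|)\le(1-2\lambda)d|B|$, and hence $|B|\le|N_r|/\lambda$. Each step adds at most $b$ vertices, so these bounds persist. Let $B_u$ be the final set. It has at most $n^{\eps/16}$ vertices.

We claim that $\psi(u)\in B_u$ for every $\psi$ close to $\phi$. Suppose not, and for $0\le j\le r$ put
\[
T_j=\{v\in N_j:\psi(v)\notin B_u\}.
\]
Then $T_0=\{u\}$. Since $\phi(N_r)\subseteq B_u$, the two embeddings differ at every vertex of $T_j$. So $|T_j|\le b$ and all vertices of $T_j$ are light. For $j<r$, an edge meeting $T_j$ therefore has both ends in $N_{j+1}$. Its image under $\psi$ lies inside $B_u\cup\psi(T_{j+1})$ but not inside $B_u$. As $\psi(T_{j+1})$ cannot be added to $B_u$, (\ref{core}) gives
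\[
d|T_j|\le i_F(T_j)\le e_\Gamma(B_u\cup\psi(T_{j+1}))-e_\Gamma(B_u)<(1-\lambda)d|T_{j+1}| .
\]
Thus $1<(1-\lambda)^rb\le1/2$, a contradiction.

It follows that each edge $uv$ of $F$ has at most $|B_u||B_v|\le n^{\eps/8}$ possible images.
\end{proof}

\subsection{Resampling}

We condition on one output of the algorithm and ask where a second output can lie. Conditional arguments of this kind were developed for spin glasses and perceptrons in \cite{HS,GHLS}.

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
Let $\Alg$ have sensitivity $L$ and success probability $s$. Put $K=(b/L)^{1/3}$ and $\tau=\min\{1,K/e(F)\}$. Independently take $G\sim G(n,p)$, $G^*\sim G(n,q/2)$, and a set $R$ containing each pair with probability $\tau$. Form $\tilde G$ by keeping each edge of $G^*$ independently with probability $2p/q\le2n^{-\eps/2}$. Then
\[
G'=(G\setminus R)\cup(\tilde G\cap R)
\]
is a $\tau$-resampling of $G$. Both graphs lie in $\Gamma=G\cup G^*$, which is sparse w.h.p.\ by Lemma~\ref{sparse}.

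Given the seed, $R$ and $G\setminus R$, the graphs $G$ and $G'$ are independent and identically distributed. By Jensen's inequality, $\Alg$ succeeds on both with probability at least $s^2$. Let $\phi$ and $\psi$ be the restrictions to $F$ of its outputs on $G$ and $G'$. If both runs succeed and $\Gamma$ is sparse, one of the following three events occurs.

\emph{The embeddings are not close.} By Markov's inequality this has probability at most $2e(F)L\tau/b\le2KL/b$.

\emph{No edge of $\psi(F)$ lies in $R$.} The set $R$ is independent of $G'$ and the seed, so this has probability at most $(1-\tau)^{e(F)}\le\ee^{-K}$.

\emph{Some embedding in $\Gamma$ that is close to $\phi$ uses an edge of $\tilde G\cap R$.} Condition on $G$, $G^*$ and the seed. This determines $\phi$, $\Gamma$ and the set of edges counted in Lemma~\ref{rigid}. Each of these lies in $\tilde G\cap R$ with probability at most $2\tau n^{-\eps/2}$. So this event has probability at most $2Kn^{-3\eps/8}=o(1)$.

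Since $\ee^{-K}\le K^{-2}$, we obtain $s^2\le3(L/b)^{2/3}+o(1)$, as required.
\end{proof}

\section{Theorem \ref{spanning}}

From now on $D=\Delta-1$. We replace $H$ by a slightly smaller graph $H^+$ in which some vertices can play several roles, and show that this flexibility costs almost nothing in $b$-degeneracy. We then use the flexibility to cover the remaining vertices. Robust matching templates are due to Montgomery \cite{Mon}, and were applied to bounded-degree graphs by Ferber and Nenadov \cite{FN}.

We need two elementary facts about a graph $H$ of maximum degree at most $\Delta$, where $\Delta\ge3$. First, every nonempty subgraph $J$ satisfies
\begin{equation}\label{dens}
e(J)\le\tfrac12v(J)\min\{\Delta,v(J)-1\}\le\tfrac12(\Delta+1)(v(J)-1)\le D(v(J)-1).
\end{equation}
Second, if $Q$ is a connected set and $T\subseteq Q$, then
\begin{equation}\label{conn}
\#\{\text{edges meeting $T$ but not $Q\setminus T$}\}\le
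\begin{cases}D|T|&\text{if }T\ne Q,\\ D|T|+1&\text{if }T=Q.\end{cases}
\end{equation}
Indeed, a component of $H[T]$ with $s$ vertices meets at most $\Delta s-(s-1)$ edges, and if $T\neq Q$ then one of these meets $Q\setminus T$.

\subsection{The auxiliary graph}

\begin{lemma}\label{template}
For every $k$ there is $C$ such that, for every $t\ge1$, one can construct in polynomial time a bipartite graph $\Tem$ with classes $X,Y$, and a set $X^*\subseteq X$, such that:
\begin{enumerate}
\item[(a)] $|Y|\le Ct$, $|X|=|Y|+t$ and $|X^*|=2t$;
\item[(b)] deleting any $t$ vertices of $X^*$ leaves a graph with a perfect matching;
\item[(c)] $\Tem$ has maximum degree at most $3$ and girth greater than $k$, and its vertices of degree $3$ are at pairwise distance greater than $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem~\ref{gg} with $N=2t$ and delete $t$ of the outputs. Replace each vertex by a directed path whose first vertices take one incoming arc each and whose remaining vertices take one outgoing arc each. An input is now the first vertex of its path, and an output the last. Then subdivide every arc $k$ times. Any $t$ inputs are still joined to the $t$ outputs by disjoint paths. All in-degrees and out-degrees are at most $2$, and all total degrees are at most $3$.

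Let $X$ have a vertex $w^+$ for each $w$ that is not an output, and let $Y$ have a vertex $w^-$ for each $w$ that is not an input. Join $w^-$ to $w^+$ when both exist, and join $w^+$ to $z^-$ for every arc $(w,z)$. Let $X^*$ correspond to the inputs. Properties (a) and (c) are immediate. For (b), link the $t$ remaining inputs to the outputs. Use the edges given by the arcs of these paths, and $w^-w^+$ for every other remaining $w$.
\end{proof}

Let $k$ be a constant, large in terms of $\Delta$ and $\eps$. Greedily choose $\Omega(n)$ \emph{centres} in $H$ at pairwise distance greater than $3k$. If $\Delta=3$, choose them among the vertices on no cycle of length $3$ or $4$. Let $m=2\lfloor\gamma n\rfloor$, where $\gamma>0$ is sufficiently small in terms of $k$ and $\Delta$.

For each of the first $m$ centres, let $P_i$ be a connected set of $k$ vertices containing it, or its whole component if that is smaller. Choose $u_i\in P_i$ such that $Q_i=P_i\setminus\{u_i\}$ is connected or empty. Put
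\[
h=\sum_{i=1}^m|Q_i|,\qquad t=h+m/2\le km,
\]
and take $\Tem$ from Lemma~\ref{template}. Since $\gamma$ is small, we may identify $Y$ with a set of further centres.

To form $H^+$, delete $Y$ and all the $P_i$ from $H$, add the vertex set $X$, and for every edge $xy$ of $\Tem$ join $x$ to all of $N_H(y)$. Then $H^+$ has maximum degree at most $3\Delta$, and
\[
v(H^+)=n-(m+h)+t=n-m/2 .
\]

\begin{lemma}\label{auxdens}
Every nonempty $J\subseteq H^+$ satisfies $e(J)\le(D+4D/k)(v(J)-1)$.
\end{lemma}

\begin{proof}
Let $X_J=X\cap V(J)$. For $y\in Y$ put $a_y=|N_H(y)\cap V(J)|$, and let $Y_J=\{y:a_y>0\}$. Let $\Tem_J$ be the subgraph of $\Tem$ induced on $X_J\cup Y_J$, and let $j_y\le3$ be the degree of $y$ in it. If $\Tem_J$ has no vertices, then $J\subseteq H$ and (\ref{dens}) applies. So assume that it has a vertex.

Form a subgraph of $H$ from $J-X$ by adding each $y\in Y_J$ with its $a_y$ edges. For a component $K$ of this subgraph, write $K^\circ=K-Y$ and $s=|V(K)\cap Y|$. We claim that
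\begin{equation}\label{local}
Dv(K^\circ)-e(K^\circ)-\sum_{y\in V(K)\cap Y}j_y(a_y-D)\ge Ds .
\end{equation}
If $s=0$, or if $s=1$ and $a_y\le D$, this follows from (\ref{dens}). If $s\ge2$, then $v(K^\circ)\ge ks$ because the centres are far apart. The left side is then at least $(D-\Delta/2)ks-3s\ge Ds$.

In the remaining case $s=1$ and $a_y=\Delta$. Put $v=v(K^\circ)\ge\Delta$. It suffices to show that $e(K^\circ)\le D(v-1)-3$. Summing degrees gives $e(K^\circ)\le\lfloor\Delta(v-1)/2\rfloor$, which is enough if $\Delta\ge4$, or if $\Delta=3$ and $v\ge6$. If $\Delta=3$ and $v=3,4,5$, then $e(K^\circ)\le0,1,3$ respectively, since $y$ lies on no cycle of length $3$ or $4$. This proves (\ref{local}).

At most $\sum_yj_ya_y$ edges of $J$ meet $X$, and $\sum_yj_y=e(\Tem_J)$. Summing (\ref{local}) over the components therefore gives
\[
Dv(J)-e(J)\ge D\big(v(\Tem_J)-e(\Tem_J)\big).
\]
If $\Tem_J$ is a forest, the right side is at least $D$ and we are done. By Lemma~\ref{template}(c), a component of $\Tem_J$ containing a cycle has more than $k$ vertices, and at most a $2/k$ fraction of them have degree $3$. So if there is such a component, then $e(\Tem_J)-v(\Tem_J)+1\le2v(\Tem_J)/k$. The sets $N_H(y)$ are disjoint, so $v(\Tem_J)\le v(J)\le2(v(J)-1)$, and the lemma follows.
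\end{proof}

\begin{lemma}\label{auxdeg}
For $b=3\Delta k^2$ we have $d_b(H^+)\le D+6\Delta/k$.
\end{lemma}

\begin{proof}
Given a nonempty $F\subseteq H^+$, we need a set $S$ with $1\le|S|\le b$ and $i_F(S)\le(D+6\Delta/k)|S|$. We may assume that $F$ is connected. By Lemma~\ref{auxdens} we may also assume that $v(F)>b$, since otherwise $S=V(F)$ will do.

Suppose that $F-X$ contains a connected set $S$ of $k$ vertices. It meets at most one set $N_H(y)$ with $y\in Y$, so its degrees in $F$ sum to at most $\Delta k+2\Delta$. Hence $i_F(S)\le Dk+2\Delta+1$, as required.

Otherwise, every component of $F-X$ has fewer than $k$ vertices and meets exactly one set $N_H(y)$. Map that component to $y$, and map each vertex of $X\cap V(F)$ to itself. The image of $F$ is a connected subgraph of $\Tem$, and each of its vertices has at most $\Delta k$ preimages. It therefore has more than $3k$ vertices. By Lemma~\ref{template}(c), it contains a path of $k$ vertices that all have degree at most $2$ in $\Tem$. Let $S$ be the preimage of this path, so $k\le|S|\le\Delta k^2$. At most two edges of $\Tem$ leave the path, so at most $2\Delta$ edges of $F$ leave $S$. By Lemma~\ref{auxdens}, $i_F(S)\le(D+4D/k)|S|+2\Delta$, which suffices.
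\end{proof}

\subsection{The embedding}

\begin{proof}[Proof of Theorem~\ref{spanning}]
Using its own randomness, the algorithm writes $G(n,p)$ as the union of three independent copies $G_1,G_2,G_3$ of $G(n,p')$, where $p'\ge p/3$. Put $d=D+6\Delta/k$, with $k$ so large that $1/d\ge1/D-\eps/4$. By Lemma~\ref{pEbound}, Lemma~\ref{auxdens} and (\ref{dens}),
\[
p'\ge n^{\eps/2}\max\{\pE(H),\pE(H^+),n^{-1/d}\}.
\]

\emph{Step 1.} Use Lemmas~\ref{ordering} and \ref{auxdeg} and Proposition~\ref{embed} to find an embedding $\phi$ of $H^+$ in $G_1$. We keep its values on $V(H^+)\setminus X$.

\emph{Step 2.} Let $M$ consist of the $m/2$ vertices missed by $\phi$ and any $m/2$ vertices of $\phi(X^*)$. Call $z\in M$ suitable for $u_i$ if, in $G_2$, it is adjacent to all of $\phi(N_H(u_i)\setminus P_i)$. These $m$ sets have size at most $D$, and are disjoint from each other and from $M$. So the suitability events are independent, each with probability at least $(p')^D\ge n^{-1+\eps}$. This is above the threshold $(\log m)/m$ for a perfect matching in a random bipartite graph \cite{Bol}. Find such a matching and use it to place $u_1,\dots,u_m$ on $M$.

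\emph{Step 3.} The nonempty sets $Q_i$ are the blocks of a $(k,d)$-ordering of $H-Y$, with all other vertices in $S_0$. This follows from (\ref{conn}), together with (\ref{dens}) applied to $H[P_i]$ when $P_i$ is a whole component. The set $Z=\phi(X^*)\setminus M$ has $2t-m/2=h+t$ vertices, and $t\ge m/2$. So Proposition~\ref{embed}, applied in $G_3$, places all the $Q_i$ in $Z$.

\emph{Step 4.} Only $Y$ remains. Steps 2 and 3 used exactly $m/2+h=t$ vertices of $\phi(X^*)$, and no other vertex of $\phi(X)$. Delete the corresponding vertices from $\Tem$, and take a perfect matching of what remains. If $y$ is matched to $x$, place $y$ at $\phi(x)$. By the definition of $H^+$, this vertex is adjacent to all of $\phi(N_H(y))$.

Each step succeeds w.h.p.\ and takes polynomial time.
\end{proof}

For smaller graphs, the same exponent is attained within the class to which our lower bounds apply.

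\begin{proposition}\label{stableupper}
Fix $\Delta\ge3$ and $\eps>0$. If $H$ has maximum degree at most $\Delta$, $v(H)\le n^{\eps/50}$ and $p\ge n^{-1/D+\eps}$, then a polynomial-time algorithm of sensitivity $O(1)$ embeds $H$ w.h.p.
\end{proposition}

\begin{proof}
For a large constant $k$, take a maximal family of disjoint connected $k$-sets. Attach each component of the remainder to an adjacent member, or make it a block of its own if there is none. This partitions $H$ into connected blocks of bounded size $b$. Colour the blocks with $O(1)$ colours so that adjacent blocks differ, and order them by colour. By (\ref{dens}) and (\ref{conn}) this is a $(b,D+1/k)$-ordering.

Give each block a private set of $\lfloor n/v(H)\rfloor$ vertices, and let it take its first extension there in a fixed order. Different blocks examine disjoint sets of pairs. So by Lemma~\ref{many}, with $|I|=1$ and $\eps/2$ in place of $\eps$, all blocks succeed w.h.p.

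The image of a vertex depends on $O(1)$ blocks, namely those reached from its own along paths of decreasing colour. Suppose that, in both runs, the extensions chosen for these blocks use no resampled pair. Then the runs agree on these blocks, by induction and the argument of Lemma~\ref{examples}(c). This supposition fails with probability $O(\tau)$.
\end{proof}

\section{Theorem \ref{linear}}

Lemma~\ref{rigid} does not reach linear distances, so here we exclude a whole sequence of embeddings. The choice of sequence follows Wein's argument for independent sets \cite{Wein}. The use of a reversible chain to treat success and stability together is due to Huang and Sellke \cite{HS}. Let $H$ be as in Theorem~\ref{linear}, and put $\xi=\beta/8$.

\begin{lemma}\label{components}
Deleting $m\le2\xi n$ edges from $H$ leaves at most $(1/D+\eps/2)m+2/\beta$ components.
\end{lemma}

\begin{proof}
Call a component \emph{small} if it has at most $\beta n/2$ vertices. At most $2/\beta$ are not small. Take any $\kappa$ small components whose union $S$ has at most $\beta n$ vertices. Since $i_H(S)=\Delta|S|-e(H[S])\ge(D-\eps)|S|$, we have
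\[
m\ge\sum_C\big((D-\eps)v(C)-e(C)\big),
\]
where $C$ runs over the chosen components. Each term is at least $(D-1-2\eps)v(C)\ge v(C)/2$. Each is also at least $D-\eps$: for a tree use $e(C)=v(C)-1$, and otherwise use $v(C)\ge3$ and $\eps\le1/5$. Hence $m\ge|S|/2$ and $m\ge(D-\eps)\kappa$.

If the small components had more than $\beta n$ vertices in total, we could choose $\beta n/2<|S|\le\beta n$, contradicting $m\le\beta n/4$. So we may choose them all, and their number is at most $m/(D-\eps)\le(1/D+\eps/2)m$.
\end{proof}

Put $\ell=\lceil10/(\eps\xi)\rceil$. Call a sequence $\phi_0,\dots,\phi_\ell$ of embeddings of $H$ \emph{gradual} if, for each $j\ge1$, between $\xi n$ and $2\xi n$ edges of $\phi_j(H)$ lie outside $\Gamma_j=\bigcup_{i<j}\phi_i(H)$.

\begin{lemma}\label{gradual}
If $p^*\le n^{-1/D-3\eps/4}$, then $G(n,p^*)$ contains a gradual sequence with probability at most $n^{-n}$.
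\end{lemma}

\begin{proof}
There are at most $n^n$ choices for $\phi_0$. Given $\phi_0,\dots,\phi_{j-1}$, choose the $m$ edges of $H$ that $\phi_j$ maps outside $\Gamma_j$. Each component of the rest of $H$ is mapped into $\Gamma_j$, which has maximum degree at most $\ell\Delta$. So there are at most $n$ choices for one vertex of each component, and at most $\ell\Delta$ for each further vertex. By Lemma~\ref{components}, the sum of $(p^*)^m$ over all choices of $\phi_j$ is at most
\[
2^{\Delta n}(\ell\Delta)^nn^{2/\beta}\max_{m\ge\xi n}n^{-\eps m/4}\le n^{-\eps\xi n/5}.
\]
The new edges at different steps are distinct. So the expected number of gradual sequences is at most $n^{n-\ell\eps\xi n/5}\le n^{-n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{linear}]
Suppose that $\Alg$ has sensitivity $L=o(n)$, and succeeds with probability at least a constant $s>0$ for infinitely many $n$. Put
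\[
\tau=\frac{\xi s^2}{2\Delta L},\qquad g=\Big\lceil\frac{\log(2\ell\Delta)}{\tau}\Big\rceil,\qquad K=\ell g=o(n).
\]
Let $G_0\sim G(n,p)$, and let each $G_{t+1}$ be a $\tau$-resampling of $G_t$. Run $\Alg$ on all of them with one seed. Call a step \emph{good} if $\Alg$ succeeds at both of its ends and the outputs differ at no more than $\xi n/\Delta$ vertices. As in the proof of Theorem~\ref{main}(ii), both runs succeed with probability at least $s^2$. By Markov's inequality, a step is therefore good with probability at least $s^2-L\tau\Delta/\xi=s^2/2$.

Fix the seed, and let $\pi$ be the law of $G(n,p)$. Apply Theorem~\ref{br} to the vector $\sqrt\pi$ and the symmetric matrix with entries
\[
\frac{\Pr(G_0=G,\ G_1=G')}{\sqrt{\pi(G)\pi(G')}}\,\mathbf 1_{\{(G,G')\text{ is good}\}} .
\]
Averaging over the seed with Jensen's inequality, we find that the first $K$ steps are all good with probability at least $(s^2/2)^K=\ee^{-o(n)}$.

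We now bound this probability from above. Let $t_0=0$ and $\phi_0=\Alg(G_0)$, provided this run succeeds. For $1\le j\le\ell$, let $t_j$ be the first time after $t_{j-1}$ at which the output is an embedding with at least $\xi n$ edges outside $\Gamma_j$, and let $\phi_j$ be that output.

Suppose that $t_{j-1}$ is finite, and condition on the seed and the history up to that time. The graph $\Gamma_j$ has at most $\ell\Delta n/2$ edges. They are present in $G_{t_{j-1}+g}$ independently, each with probability at most $(1-\tau)^g+p\le1/(\ell\Delta)$. By Chernoff's bound, fewer than $n$ are present, except with probability at most $\ee^{-n/6}$. When fewer than $n$ are present, every embedding in $G_{t_{j-1}+g}$ has at least $\Delta n/2-n\ge\xi n$ edges outside $\Gamma_j$.

Suppose the first $K$ steps are good and none of these $\ell$ exceptional events occurs. Then $t_j\le jg$ for all $j\le\ell$. A good step changes the images of at most $\xi n$ edges, so by the minimality of $t_j$ the sequence $\phi_0,\dots,\phi_\ell$ is gradual. It lies in $G_0\cup\dots\cup G_K$, which is a binomial random graph of density at most $(1+K\tau)p=O(p)$. Lemma~\ref{gradual} now gives
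\[
\ee^{-o(n)}\le\ell\ee^{-n/6}+n^{-n},
\]
which is false for large $n$.
\end{proof}

\section{Conclusion}

For almost-spanning graphs, Theorem~\ref{main} shows that $b$-degeneracy is the one parameter that has to be added to the expectation threshold when we ask for an algorithm. For spanning graphs of maximum degree $\Delta\ge4$, Theorems~\ref{spanning} and \ref{linear} identify the worst-case exponent as $1/(\Delta-1)$.

Our lower bounds are unconditional, but they concern algorithms of small sensitivity. They do not exclude every polynomial-time algorithm, and there are easy problems on which stable algorithms fail \cite{LS}. Nor do we claim that our algorithms are stable beyond the setting of Proposition~\ref{stableupper}.

Several questions are not settled here. One is whether Theorem~\ref{main} holds for all $b\le n$. Another is whether the factor $n^\eps$ can be made polylogarithmic; as it stands, the theorem says nothing about gaps of size $n^{o(1)}$. Finally, part (ii) applies to spanning graphs, while part (i) leaves $\eps n$ vertices unused. For a typical regular graph, covering these last vertices does not change the exponent. We have not determined what it costs for an arbitrary spanning graph.

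\end{document}
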